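\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\fra}{\mathfrak a}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frh}{\mathfrak h}
\newcommand{\frj}{\mathfrak j}
\newcommand{\frl}{\mathfrak l}
\newcommand{\frm}{\mathfrak m}
\newcommand{\frn}{\mathfrak n}
\newcommand{\frp}{\mathfrak p}
\newcommand{\frq}{\mathfrak q}
\newcommand{\frz}{\mathfrak z}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbO}{\mathbb O}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\caA}{\mathcal A}
\newcommand{\caD}{\mathcal D}
\newcommand{\caE}{\mathcal E}
\newcommand{\caJ}{\mathcal J}
\newcommand{\caW}{\mathcal W}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\WF}{\operatorname{WF}}

\newtheorem{theorem}[equation]{Theorem}
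\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Annihilators of unitary representations]{Annihilators of unitary representations\\ and finite $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the annihilator of an irreducible unitary representation of a semisimple Lie group comes from a finite dimensional unitary module over a finite $W$-algebra. For complex groups this module has dimension one, which strengthens Vogan's theorem on complete primeness. As a result, every such annihilator of a complex group is obtained by parabolic induction from one of finitely many ideals, twisted by a character. If the associated nilpotent orbit has a perfect centralizer, the representation is unipotent. The last statement extends to real groups when the reductive centralizer has no compact factor. There is no restriction on the infinitesimal character.
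\end{abstract}

\maketitle

\section{Introduction}

Let $G_\bbR$ be a connected semisimple Lie group with finite center, and let $\frg$ be the complexification of its Lie algebra $\frg_\bbR$. The annihilator $I\subset U(\frg)$ of an irreducible unitary representation $\pi$ is a primitive ideal. Its associated variety is the closure of a nilpotent orbit $\bbO$. For $e\in\bbO$, Premet \cite{P1} defined the \emph{finite $W$-algebra}
\[
\caW=U(\frg,e).
\]
Losev \cite{L1,L2} attaches to $I$ finitely many simple $\caW$-modules, all of the same finite dimension $d(I)$. If the group is complex, write $I_L$ for the annihilator of $\pi$ in the enveloping algebra of holomorphic derivatives. The following restriction on $I_L$ goes back to \cite{V2}.

\smallskip
\noindent{\bf Vogan's theorem.} For a unitary representation of a complex group, the ideal $I_L$ is completely prime.
\smallskip

The orbit method suggests that much more is true. Its basic objects are the \emph{unipotent} representations, which quantize nilpotent orbits and their covers. They are defined through their annihilators in \cite{LMM}.

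\smallskip
\noindent{\bf Exhaustion problem.} Show that all unitary representations arise from unipotent representations of Levi subgroups by induction and deformation.
\smallskip

Unitary representations with strongly regular infinitesimal character were classified by Salamanca-Riba \cite{SR}. The singular case is the motivation for Xiao's proof of the singular Jantzen Conjecture \cite{X}, which was our starting point. Jantzen filtrations underlie the algorithms of \cite{V1,ALTV}, and Davis and Vilonen \cite{DV} gave a criterion in terms of the Hodge filtration. These methods decide whether a given representation is unitary. There is also recent progress on existence: unipotent representations of complex groups are unitary \cite{DM}, and the unitarity of Arthur packets is the subject of \cite{AIMV}. Exhaustion is known through explicit classifications, notably Barbasch's for complex classical groups \cite{Ba}. In this paper we give a uniform argument in the direction of exhaustion. It uses neither Jantzen filtrations nor a classification.

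A real form of $\bbO$ gives $\caW$ an anti-involution. Our main result (Theorem \ref{thm1}) says that, for each real form of $\bbO$ in the wave front set of $\pi$, \emph{one of the simple $\caW$-modules attached to $I$ is unitary}. For a complex group it follows that
\begin{equation}\label{ieq1}
d(I_L)=1
\end{equation}
(Theorem \ref{thm3}). This implies complete primeness \cite{L1}. It is strictly stronger, since outside type $A$ there are completely prime ideals with $d>1$ \cite{P2}.

We draw three consequences for complex groups. First, $I_L$ is a minimal prime over an ideal induced from a Levi subalgebra, and up to a twist by a character the inducing ideal lies in a finite list (Theorem \ref{thm4}). Second, the multiplicity of $\overline\bbO$ in the associated cycle of $\pi$ is at most $|\pi_1(\bbO)|$ (Corollary \ref{cor1}). Third, $\pi$ is unipotent whenever the centralizer of $e$ is perfect (Corollary \ref{cor2}). This settles exhaustion for all rigid orbits except six, and in particular for $14$ of the $17$ nonzero rigid orbits of $E_8$. The third statement extends to real groups when the reductive centralizer has no compact factor (Theorem \ref{thm2}).

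We do not solve the whole exhaustion problem. Theorem \ref{thm4} concerns annihilators and does not say which twists give unitary representations. Moreover, in exceptional types our finite list contains ideals that we cannot identify with unipotent ones (Remark \ref{rem}).

Here is the idea of the proof. If no module attached to $I$ is unitary, then $-1$ is a sum of Hermitian squares in a quotient of $\caW$. Losev's decomposition theorem lifts this identity to $U(\frg)$, up to an error which vanishes to high order at $e$. A vector of $\pi$ concentrated at $e$ does not see the error, and a contradiction results. Such vectors are constructed from wave packets, in the manner of \cite{F} and \cite{NV}. The passage to (\ref{ieq1}) uses the fact that holomorphic derivatives commute with their adjoints, as Vogan's theorem does. The closest precedent known to us for Theorem \ref{thm1} is Li's classification of low rank unitary representations of classical groups \cite{Li}.

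Section 2 recalls $W$-algebras and constructs the anti-involution. The concentrated vectors are produced in Section 3. Section 4 contains the main theorem and its consequences for real groups. Complex groups are treated in Section 5.

\section{Preliminaries}

\subsection{Wave front sets}
Put $U=U(\frg)$, and let $\sigma$ be the conjugate linear anti-involution of $U$ with $\sigma(y)=-y$ for $y\in\frg_\bbR$. On the smooth vectors of $\pi$, the operator $\pi(\sigma(a))$ is adjoint to $\pi(a)$. Hence $\sigma(I)=I$.

For vectors $u,u'$ of $\pi$, consider the function $z\mapsto\langle\pi(\exp z)u,u'\rangle$ on $\frg_\bbR$. The \emph{wave front set} $\WF(\pi)\subset i\frg_\bbR^*$ is the closure of the set consisting of $0$ and of all $i\eta$ such that $(0,\eta)$ lies in the wave front set of one of these functions \cite{H}. For linear groups,
\begin{equation}\label{wf}
\WF(\pi)\cap\bbO\neq\emptyset
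\end{equation}
by \cite{H,BV,R}. We shall use (\ref{wf}) only for complex groups.

\subsection{Finite $W$-algebras}
Let $\chi=(e,\cdot)\in\frg^*$ be nilpotent, where $(\,,)$ is the Killing form, and let $\bbO$ be its orbit. Choose an $\mathfrak{sl}_2$-triple $(e,h,f)$. Let $G$ be the simply connected group with Lie algebra $\frg$. Denote by $Q\subset G$ the centralizer of the triple and by $\frq$ its Lie algebra. We have $\frg=V\oplus\frg_e$, where $V=[\frg,f]$ and $\frg_e$ is the centralizer of $e$. The form $\omega(u,v)=\chi([u,v])$ is symplectic on $V$. Set
\[
U_\hbar=T(\frg)[\hbar]/(xy-yx-\hbar^2[x,y]),\qquad
\bbA=T(V)[\hbar]/(uv-vu-\hbar^2\omega(u,v)).
\]
Give $\hbar$ degree $1$, and give $x$ degree $j+2$ when $[h,x]=jx$. Then $Q\times\bbC^*$ acts on both algebras.

Let $\frm\subset U_\hbar$ be the ideal generated by $\hbar$ and all $x-\chi(x)$. Denote by $\widehat U$ the $\frm$-adic completion, with maximal ideal $\widehat\frm$, and by $\widehat\bbA$ the completion of $\bbA$ at the origin. The map $x\mapsto\hbar^2x$ embeds $U_\hbar$ in $U[\hbar]$. For an ideal $I\subset U$, put $I_\hbar=U_\hbar\cap I[\hbar]$ and let $\widehat I$ be its closure in $\widehat U$.

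\begin{definition}
A \emph{frame} is a $Q\times\bbC^*$-equivariant linear map $\iota:V\to\widehat\frm$ such that
\[
\iota(v)\equiv v-\chi(v)\pmod{\widehat\frm^2},\qquad[\iota(u),\iota(v)]=\hbar^2\omega(u,v).
\]
\end{definition}

We need the following results of Losev.

\begin{theorem}[\cite{L1,L2}]\label{losev}
There is a frame $\iota$ with the properties below. Let $\widehat\caW$ be the centralizer of $\iota(V)$ in $\widehat U$.
\begin{itemize}
\item[(1)] Multiplication identifies $\widehat U$ with $\widehat\bbA\,\widehat\otimes_{\bbC[[\hbar]]}\widehat\caW$. The homogeneous elements of $\widehat\caW$ span the Rees algebra $\caW_\hbar$ of $\caW=U(\frg,e)$, and $\widehat\caW$ is its completion.
\item[(2)] For each ideal $I\subset U$ there is a $Q$-stable ideal $I_\dagger\subset\caW$ such that $\widehat I$ is the completed tensor product of $\widehat\bbA$ with the closure of the Rees ideal of $I_\dagger$.
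\item[(3)] Suppose that $I$ is primitive with associated variety $\overline\bbO$. Then $\caW/I_\dagger$ is semisimple, and its dimension is the multiplicity of $\overline\bbO$ in $U/I$. Its simple modules form one orbit of $Q/Q^\circ$. Each finite dimensional simple $\caW$-module occurs for exactly one such $I$.
\end{itemize}
\end{theorem}

In case (3) we say that these simple modules and $I$ are \emph{attached} to each other, and write $d(I)$ for their dimension.

The algebra $\gr\caW$ is a polynomial Poisson algebra with generators of positive degree. Its augmentation ideal $\frm_0$ is a Poisson ideal, and $\frm_0/\frm_0^2\simeq\frg_e$ as Lie algebras with $Q$-action \cite{P1}.

\begin{lemma}\label{linear}
Let $\caJ$ be a proper ideal of $\caW$. The image $\frj$ of $\gr\caJ$ in $\frg_e$ is an ideal. If $\frj=\frg_e$, then $\dim\caW/\caJ=1$. In particular, if $\frg_e$ is perfect, then $\caW$ has at most one module of dimension one.
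\end{lemma}

\begin{proof}
The ideal $\gr\caJ$ is graded, Poisson and contained in $\frm_0$. So $\frj$ is an ideal. If $\frj=\frg_e$, then $\gr\caJ=\frm_0$ by the graded Nakayama lemma. For the last statement, take for $\caJ$ the ideal generated by all commutators. If it is proper, then $\frj\supset[\frg_e,\frg_e]$.
\end{proof}

The \emph{unipotent ideal} $I(\bbO)$ is the kernel of the map from $U$ to the canonical quantization of $\bbC[\bbO]$ \cite{LMM}. It is primitive with associated variety $\overline\bbO$. Its multiplicity is one, because $\bbC[\bbO]$ has generic rank one on $\overline\bbO$. Therefore $d(I(\bbO))=1$.

\subsection{The anti-involution}
Now suppose that $\chi\in i\frg_\bbR^*$. Then $e\in i\frg_\bbR$, and we choose $h\in\frg_\bbR$ and $f\in i\frg_\bbR$. The group $Q$ is defined over $\bbR$, and we put $\frq_\bbR=\frq\cap\frg_\bbR$. Extend $\sigma$ to $U_\hbar$ by $\sigma(\hbar)=\hbar$. It preserves the grading, $V$ and $\frm$, so it extends to $\widehat U$.

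The first part of the next lemma is a standard fact, used throughout Losev's work. We prove it because the same argument gives the second part.

\begin{lemma}\label{frames}
\begin{itemize}
\item[(1)] Any two frames differ by an equivariant continuous automorphism of $\widehat U$ which fixes $\hbar$ and preserves every $\widehat I$. Thus Theorem \ref{losev} holds for all frames.
\item[(2)] There is a frame which commutes with $\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\{a,b\}=\hbar^{-2}[a,b]$. Then $\{\widehat\frm^i,\widehat\frm^j\}\subset\widehat\frm^{i+j-2}$. Let $\iota$ and $\iota+\gamma$ be frames with $\gamma(V)\subset\widehat\frm^k$, where $k\geq2$. Comparing their commutation relations gives
\[
\{\iota(u),\gamma(v)\}\equiv\{\iota(v),\gamma(u)\}\pmod{\widehat\frm^k}.
\]
The associated graded algebra of $\widehat U$ for the $\widehat\frm$-adic filtration is $\bbA\otimes S(\frg_e)$. Symmetrization identifies it with the space $S(V)\otimes S(\frg_e)[\hbar]$, on which $\{\iota(u),\cdot\}$ acts as the derivative in the direction $\omega(u,\cdot)$. By the polynomial Poincar\'e lemma there is $a\in\widehat\frm^{k+1}$ with
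\[
\gamma(v)\equiv\{a,\iota(v)\}\pmod{\widehat\frm^{k+1}}\quad\text{for all }v\in V.
\]
Since $Q\times\bbC^*$ is reductive, we may take $a$ to be $Q$-invariant and of degree $2$.

The derivation $\{a,\cdot\}$ raises the $\widehat\frm$-adic order by at least $k-1$. Hence $\Theta_s=\exp(s\{a,\cdot\})$ is an equivariant automorphism. It preserves $\widehat I$, because $\widehat U/\widehat I$ has no $\hbar$-torsion. Moreover $\Theta_s\iota\equiv\iota+s\gamma$ modulo $\widehat\frm^{k+1}$. Taking $s=1$ and iterating over $k$ proves (1).

If $\iota$ is a frame, so is $\sigma\iota\sigma$. Apply the above to $\gamma=\sigma\iota\sigma-\iota$, which satisfies $\sigma\gamma\sigma=-\gamma$. The frame $\Theta_{1/2}\iota$ then commutes with $\sigma$ modulo $\widehat\frm^{k+1}$. Iterating proves (2).
\end{proof}

Fix any frame as in (2). Then $\sigma$ preserves $\widehat\caW$ and $\caW_\hbar$. It induces a conjugate linear anti-involution $\sigma$ of $\caW=\caW_\hbar/(\hbar-1)$, which commutes with $\exp\frq_\bbR$. If $\sigma(I)=I$, then $\sigma(I_\dagger)=I_\dagger$. A $\caW$-module is \emph{unitary} if it has a positive definite Hermitian form for which $\sigma(b)$ is adjoint to $b$ for all $b\in\caW$.

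\section{Vectors concentrated at a nilpotent element}

Let $\pi$, $I$ and $\bbO$ be as in the introduction. For $t>0$, let $\pi_t$ be the action of $U_\hbar$ on smooth vectors in which $\hbar$ acts by $t$ and $y\in\frg$ acts by $t^2\pi(y)$. It kills $I_\hbar$, and $\pi_t(\sigma(a))$ is adjoint to $\pi_t(a)$. The goal of the section is the following result.

\begin{prop}\label{vectors}
Let $\chi\in\WF(\pi)\cap\bbO$. There are constants $A,\delta>0$, a sequence $t_n\to0$ and smooth vectors $w_n$ such that $\|w_n\|\geq t_n^A$ and
\[
\|\pi_{t_n}(a)w_n\|=O(t_n^{\delta N})
\]
for every $N\geq0$ and every $a\in\frm^N$.
\end{prop}

If $\chi=0$, a constant sequence of vectors will do. So assume that $\chi\neq0$.

\subsection{Wave packets}
Fix a unit vector $u$. For $\varphi\in C_c^\infty(\frg_\bbR)$, $z\in\frg_\bbR$ and $\eta\in\frg_\bbR^*$, put
\[
w_{t,z,\eta}[\varphi]=\int_{\frg_\bbR}\varphi(x)\,e^{-i\eta(x)/t}\,\pi(\exp(z+tx))u\,dx.
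\]
Its norm is at most $\|\varphi\|_{L^1}$. When $z$ and $t$ are small, it is a smooth vector. From now on $\varphi$ is fixed, with $\int\varphi=1$.

\begin{lemma}\label{lower}
Suppose that $(0,\eta_0)$ lies in the wave front set of the function $F(z)=\langle\pi(\exp z)u,u'\rangle$. Let $Z$ and $\Omega$ be neighborhoods of $0$ and $\eta_0$. Then there are $A>0$ and sequences $t_n\to0$, $z_n\in Z$, $\eta_n\in\Omega$ such that $\|w_{t_n,z_n,\eta_n}[\varphi]\|\geq t_n^A$.
\end{lemma}

\begin{proof}
Otherwise $\|w_{t,z,\eta}[\varphi]\|=O(t^N)$ for every $N$, uniformly on $Z\times\Omega$. Choose $\psi\in C_c^\infty(Z)$ equal to $1$ near $0$. By Taylor's formula there is a function $\psi_t=\psi+t\psi_1+\dots+t^{N-1}\psi_{N-1}$, where each $\psi_j$ is a combination of derivatives of $\psi$, such that
\[
\int\psi_t(z-tx)\varphi(x)\,dx=\psi(z)+O(t^N).
\]
The error is uniform in $z$ and supported in a fixed compact set. As $F$ is bounded,
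\[
\int\psi(z)F(z)e^{-i\eta(z)/t^2}dz=\int\psi_t(z)e^{-i\eta(z)/t^2}\langle w_{t,z,\eta}[\varphi],u'\rangle\,dz+O(t^N).
\]
The right side is $O(t^N)$ uniformly for $\eta\in\Omega$. Thus the Fourier transform of $\psi F$ decays rapidly in a cone around $\eta_0$, contrary to the hypothesis.
\end{proof}

\subsection{Concentration}
Put $T(z)=\ad z/(e^{\ad z}-1)$ for small $z$. For $\xi\in\frg^*$, a \emph{$\xi$-word} of length $N$ is a product of $N$ elements of $U_\hbar$, each equal to $\hbar$ or to $y-\xi(y)$, with $y$ in a fixed basis of $\frg_\bbR$.

\begin{lemma}\label{upper}
Let $z$ and $t$ be small, let $\eta$ lie in a bounded set, and put $\xi=i\eta\circ T(z)$. For each $N$ there is a constant $C_N$, independent of $t,z,\eta$, such that
\[
\|\pi_t(a)\,w_{t,z,\eta}[\varphi]\|\leq C_Nt^N
\]
for all $\xi$-words $a$ of length $N$.
\end{lemma}

\begin{proof}
For $y\in\frg_\bbR$, the operator $\pi(y)\pi(\exp z)$ is the derivative of $\pi(\exp z)$ in the direction $T(z)y$. Put $Y(x)=T(z+tx)y$. Integration by parts in $x$ gives, for any test function $\phi$,
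\[
\bigl(t^2\pi(y)-\xi(y)\bigr)w_{t,z,\eta}[\phi]=t\,w_{t,z,\eta}[D\phi],
\]
where
\[
D\phi=i\,\eta\Bigl(\frac{Y(x)-Y(0)}{t}\Bigr)\phi-\operatorname{div}(\phi Y).
\]
This holds first for smooth $u$, and then for all $u$ because $\pi(y)$ is closable. The differential operator $D$ does not enlarge supports. On the support of $\varphi$, its coefficients and all their derivatives are bounded uniformly in $t,z,\eta$. Apply the formula $N$ times and use the $L^1$ bound.
\end{proof}

\subsection{Proof of Proposition \ref{vectors}}
Since $\sigma(I)=I$, the ideal of $\overline\bbO$ has generators $f_1,\dots,f_m$ which are real on $i\frg_\bbR^*$. The variety $\overline\bbO$ is smooth at $\chi$, and its real points near $\chi$ form an open part of $G_\bbR\chi$. By the implicit function theorem there is a neighborhood $\Omega'$ of $\chi$ in $i\frg_\bbR^*$ with the following property. For each $\xi\in\Omega'$ there is an element $g$, in a fixed compact subset of $G_\bbR$, such that
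\begin{equation}\label{dist}
|g\xi-\chi|\leq C\max_j|f_j(\xi)|.
\end{equation}

By the definition of $\WF(\pi)$, Lemma \ref{lower} applies with $i\eta_0$ as close to $\chi$ as we wish. We obtain vectors $v_n=w_{t_n,z_n,\eta_n}[\varphi]$ with $\|v_n\|\geq t_n^A$ and $\xi_n:=i\eta_n\circ T(z_n)\in\Omega'$.

We claim that $\xi_n$ is close to $\overline\bbO$. Choose $l\geq1$ such that every $f_j^l$ lies in $\gr I$, and lift $f_j^l$ to $a_j\in I_\hbar$. Write $a_j=f_j(\xi_n)^l+b_{j,n}$, where $b_{j,n}$ is a combination of $\xi_n$-words of positive length. The lengths and the coefficients are bounded independently of $n$. As $\pi_{t_n}(a_j)=0$, the operator $\pi_{t_n}(b_{j,n})$ is the scalar $-f_j(\xi_n)^l$. Lemma \ref{upper} gives
\[
|f_j(\xi_n)|^{lN}\,t_n^A\leq\|\pi_{t_n}(b_{j,n}^N)v_n\|=O(t_n^N).
\]
Take $N\geq2A$. Then $f_j(\xi_n)=O(t_n^\delta)$ with $\delta=1/(2l)$.

By (\ref{dist}) there are $g_n$ in a compact set with $g_n\xi_n=\chi+O(t_n^\delta)$. Put $w_n=\pi(g_n)v_n$. These vectors satisfy the estimate of Lemma \ref{upper} for $g_n\xi_n$-words. Substitute
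\[
y-\chi(y)=\bigl(y-(g_n\xi_n)(y)\bigr)+O(t_n^\delta)
\]
in a $\chi$-word $a$ of length $N$. It follows that $\|\pi_{t_n}(a)w_n\|=O(t_n^{\delta N})$. Finally, $\frm^N$ is spanned by the $\chi$-words of length at least $N$. \qed

\section{Unitarity of modules over $W$-algebras}

Throughout this section $\chi=(e,\cdot)$ lies in $\WF(\pi)\cap\bbO$, and $\caW$ carries the anti-involution defined by a frame commuting with $\sigma$.

\begin{lemma}\label{squares}
Let $B$ be a finite dimensional semisimple algebra with a conjugate linear anti-involution $\sigma$. If no simple $B$-module is unitary, then $-1=\sum_i\sigma(b_i)b_i$ for some $b_i\in B$.
\end{lemma}

\begin{proof}
The map $\sigma$ permutes the simple factors of $B$, and we treat each orbit separately. If it exchanges two factors, take $b=(1,-1)$ in their product. If it preserves a factor $\End E$, it acts there as the adjoint for a nondegenerate Hermitian form on $E$. By hypothesis this form is indefinite. Choose an orthogonal basis whose vectors have square norm $\varepsilon_j=\pm1$. For each $j$ pick $k$ with $\varepsilon_k=-\varepsilon_j$. The matrix units satisfy $\sigma(e_{kj})e_{kj}=-e_{jj}$. Now sum over $j$.
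\end{proof}

\begin{theorem}\label{thm1}
Let $\pi$ be an irreducible unitary representation of $G_\bbR$, whose annihilator $I$ has associated variety $\overline\bbO$. Let $\chi\in\WF(\pi)\cap\bbO$. Then at least one of the simple $\caW$-modules attached to $I$ is unitary.
\end{theorem}

\begin{proof}
Suppose not. By Lemma \ref{squares} there are $b_i\in\caW$ with $1+\sum_i\sigma(b_i)b_i\in I_\dagger$. For a large $k$, lift all the $b_i$ to elements $\tilde b_i\in\caW_\hbar$ of degree $k$. Then $\hbar^{2k}+\sum_i\sigma(\tilde b_i)\tilde b_i$ lies in the Rees ideal of $I_\dagger$. By Theorem \ref{losev}(2) it lies in $\widehat I$.

Let $A$, $\delta$, $t_n$ and $w_n$ be given by Proposition \ref{vectors}. Fix $N$ with $\delta N>2k+A$. Choose $a_i\in U_\hbar$ congruent to $\tilde b_i$ modulo $\widehat\frm^N$. Then
\begin{equation}\label{key}
\hbar^{2k}+\sum_i\sigma(a_i)a_i\equiv r\pmod{I_\hbar}
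\end{equation}
for some $r\in\frm^N$. Apply both sides to $w_n$ and take the inner product with $w_n$. We get
\[
t_n^{2k}\|w_n\|^2+\sum_i\|\pi_{t_n}(a_i)w_n\|^2=\langle\pi_{t_n}(r)w_n,w_n\rangle\leq Ct_n^{\delta N}\|w_n\|.
\]
Hence $t_n^{2k+A}\leq Ct_n^{\delta N}$ for all $n$. This is impossible, since $t_n\to0$.
\end{proof}

The theorem is most restrictive when the real form of $Q$ is far from compact. Let $\fra\subset\frq_\bbR$ be the Lie algebra of a maximal $\bbR$-split torus of $Q$.

\begin{lemma}\label{split}
Let $E$ be a unitary simple module attached to $I$. Every vector of nonzero $\fra$-weight in $\caW$ acts on $E$ by zero.
\end{lemma}

\begin{proof}
The group $Q^\circ$ preserves $\Ann E$, so it acts on $\End E=\caW/\Ann E$. The subgroup $\exp\fra$ acts by automorphisms which commute with taking adjoints. Such automorphisms preserve the operator norm. On the other hand, $\fra$ acts diagonalizably with real weights. All its weights on $\End E$ are therefore zero.
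\end{proof}

\begin{theorem}\label{thm2}
Keep the hypotheses of Theorem \ref{thm1}.
\begin{itemize}
\item[(1)] If $e$ is a principal nilpotent element of the centralizer $\frl$ of $\fra$ in $\frg$, then $d(I)=1$.
\item[(2)] If $\frg_e$ is perfect and $\frq_\bbR$ has no compact simple factor, then $I$ is the unipotent ideal $I(\bbO)$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $E$ be the unitary module given by Theorem \ref{thm1}.

(1) A generic cocharacter of the split torus has centralizer $\frl$ and defines a grading $\caW=\bigoplus_j\caW_j$. By \cite{BGK} and \cite{L4},
\[
\caW_{\geq0}/(\caW_{\geq0}\cap\caW\caW_{>0})\simeq U(\frl,e).
\]
Lemma \ref{split} shows that $\End E$ is a quotient of this algebra. Since $e$ is principal in $\frl$, the algebra $U(\frl,e)$ is the center of $U(\frl)$, and so is commutative. Thus $\dim E=1$.

(2) Let $\frj\subset\frg_e$ be the ideal associated with $\Ann E$ in Lemma \ref{linear}. Each $\fra$-weight vector of $\frg_e$ lifts to a vector of the same weight in $\caW$. By Lemma \ref{split}, the ideal $\frj$ contains all the nonzero weight spaces of $\frg_e$.

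The algebra $\frq$ is the quotient of $\frg_e$ by a nilpotent ideal. It is perfect and reductive, hence semisimple. Each simple factor of $\frq$ has a nonzero $\fra$-weight, because $\frq_\bbR$ has no compact factor. So $\frq\subset\frj$. Then $\frg_e/\frj$ is both nilpotent and perfect, and $\frj=\frg_e$.

By Lemma \ref{linear}, $E$ is the only $\caW$-module of dimension one. Since $d(I(\bbO))=1$, it is attached to $I(\bbO)$. Theorem \ref{losev}(3) gives $I=I(\bbO)$.
\end{proof}

\begin{remark}\label{six}
The centralizer $\frg_e$ is perfect for every rigid orbit in a classical algebra \cite{Y}. In exceptional types it is perfect for all rigid orbits but six \cite{dG}. These are $\tilde A_1$ in $G_2$, $\tilde A_2+A_1$ in $F_4$, $(A_3+A_1)'$ in $E_7$, and $A_3+A_1$, $A_5+A_1$, $D_5(a_1)+A_2$ in $E_8$. The condition on compact factors in (2) cannot be dropped, as the representations of a compact group show.
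\end{remark}

\section{Unitary representations of complex groups}

In this section $\frg$ is the Lie algebra of a connected complex semisimple group, and $\pi$ is an irreducible unitary representation of that group. The complexification of the underlying real Lie algebra is $\frg\oplus\frg'$, and $\sigma$ exchanges the two summands. The annihilator of $\pi$ is generated by a primitive ideal $I_L\subset U(\frg)$ together with $\sigma(I_L)$. We now write $\overline\bbO$ for the associated variety of $I_L$, and $\caW=U(\frg,e)$ with $e\in\bbO$.

\subsection{Modules of dimension one}

\begin{theorem}\label{thm3}
The $\caW$-modules attached to $I_L$ have dimension one.
\end{theorem}

\begin{proof}
By (\ref{wf}), Theorem \ref{thm1} applies to $\frg\oplus\frg'$ at some point whose first component lies in $\bbO$. Choose a frame $\iota$ for $\frg$ at this component. Then $\iota\oplus\sigma\iota\sigma$ is a frame for $\frg\oplus\frg'$ which commutes with $\sigma$. The corresponding $W$-algebra is $\caW\otimes\sigma(\caW)$.

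We obtain a unitary simple module $E\otimes E'$ over this tensor product, in which $(I_L)_\dagger$ kills $E$. The image of $\caW$ is $\End E\otimes1$, and the adjoints of these operators lie in $1\otimes\End E'$. So every element of $\End E\otimes 1$ is a normal operator. A nilpotent normal operator is zero. Hence $\dim E=1$.
\end{proof}

Regard the Harish-Chandra module of $\pi$ as an irreducible $U(\frg)$-bimodule $M$. Its left annihilator is $I_L$. Its right annihilator $I_R$ also has associated variety $\overline\bbO$. It is the image of $I_L$ under a conjugate linear automorphism of $U(\frg)$ that preserves $\frg$. By transport of structure, $d(I_R)=1$ as well.

\begin{cor}\label{cor1}
The multiplicity of $\overline\bbO$ in the associated cycle of $M$ is at most $|\pi_1(\bbO)|$.
\end{cor}

\begin{proof}
Losev \cite{L2} associates with $M$ an irreducible $Q$-equivariant $\caW$-bimodule $M_\dagger$, whose dimension is this multiplicity. It is killed by $(I_L)_\dagger$ on the left and by $(I_R)_\dagger$ on the right. The differential of the action of $Q$ is the commutator with the image of $\frq$ in $\caW$.

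Both quotients of $\caW$ are commutative, so $M_\dagger$ contains a sub-bimodule of dimension one. This line is stable under $Q^\circ$. By irreducibility its translates under $Q/Q^\circ\simeq\pi_1(\bbO)$ span $M_\dagger$.
\end{proof}

\begin{cor}\label{cor2}
If $\frg_e$ is perfect, then $I_L=I_R=I(\bbO)$. In other words, $\pi$ is a unipotent representation attached to $\bbO$.
\end{cor}

\begin{proof}
By Lemma \ref{linear} and Theorem \ref{losev}(3), $I(\bbO)$ is the only primitive ideal with associated variety $\overline\bbO$ and $d=1$.
\end{proof}

Conversely, these unipotent representations are unitary by \cite{DM}.

\subsection{Induced ideals}
Let $\frp=\frl\oplus\frn$ be a standard parabolic subalgebra, with Cartan subalgebra $\frh\subset\frl$. Denote by $\frz$ the center of $\frl$ and by $\rho_\frn$ half the sum of the roots of $\frn$. For an ideal $J\subset U(\frl)$, put
\[
\Ind J=\Ann\bigl(U(\frg)\otimes_{U(\frp)}(U(\frl)/J\otimes\bbC_{-\rho_\frn})\bigr).
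\]
Suppose that $J$ is primitive with associated variety $\overline\bbO_\frl$. Then $\Ind J$ has the same infinitesimal character as $J$. Its associated variety is the closure of the orbit induced from $\bbO_\frl$.

Let $\caE(\frg,e)$ be the affine variety of one dimensional $U(\frg,e)$-modules. Write $I_y$ for the primitive ideal attached to a point $y$. Suppose that $\bbO$ is induced from the orbit of $e_\frl\in\frl$. Losev \cite[\S6]{L3} constructs a finite morphism
\begin{equation}\label{rho}
\varrho:\caE(\frl,e_\frl)=\caE([\frl,\frl],e_\frl)\times\frz^*\longrightarrow\caE(\frg,e)
\quad\text{with}\quad I_{\varrho(y)}\supset\Ind I_y.
\end{equation}

\begin{definition}
A primitive ideal of a semisimple Lie algebra is \emph{isolated} if it is attached to an isolated point of one of the varieties $\caE$.
\end{definition}

A semisimple Lie algebra has only finitely many isolated ideals. For an ideal $J_0\subset U([\frl,\frl])$ and $\nu\in\frz^*$, let $J_0\otimes\nu\subset U(\frl)$ be the ideal generated by $J_0$ and the elements $z-\nu(z)$, $z\in\frz$.

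\begin{theorem}\label{thm4}
Let $\pi$ be an irreducible unitary representation of a connected complex semisimple group. There are a Levi subalgebra $\frl$, an isolated ideal $J_0\subset U([\frl,\frl])$ and $\nu\in\frz^*$ such that
\[
I_L\supset\Ind(J_0\otimes\nu),
\]
and these two ideals have the same associated variety.
\end{theorem}

The proof uses the following lemma.

\begin{lemma}\label{descent}
Let $J\subset U(\frl)$ be primitive with infinitesimal character $\lambda\in\frh^*$. Assume that $\langle\lambda,\alpha^\vee\rangle\notin\bbZ$ for all roots $\alpha$ outside $\frl$. If $I=\Ind J$ is primitive and $d(I)=1$, then $d(J)=1$.
\end{lemma}

\begin{proof}
On $G/P$ there is a filtered $G$-equivariant sheaf of algebras $\caA$, whose restriction to the open cell is the tensor product of the differential operators with $U(\frl)/J$. The kernel of the natural map $U\to\Gamma(\caA)$ is $I$. The sheaf $\gr\caA$ is coherent on $G\times_P\frp$, with support $Y=G\times_P(\overline\bbO_\frl+\frn)$. This is the usual geometric form of induction; see \cite{BB,LMM}.

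First we show that $\Gamma(\caA)=U/I$. We may take $\lambda$ dominant for $\frl$. By hypothesis it is then integrally dominant for $\frg$. The sheaf $\caA$ is a quotient of the direct image of $\caD_\lambda$ under $G/B\to G/P$. Apply the Beilinson--Bernstein vanishing theorem along the fibers and on $G/B$. It shows that quasi-coherent modules over this direct image have no higher cohomology. So $U\to\Gamma(\caD_\lambda)\to\Gamma(\caA)$ is surjective.

Let $\caA_\hbar$ be the Rees sheaf, and put $M^i=H^i(G/P,\caA_\hbar)$. The moment map $Y\to\overline\bbO$ is proper, and it is finite over the open orbit $\bbO$. Hence $H^i(\gr\caA)$ is a finite $S(\frg)$-module, whose support avoids $\bbO$ when $i>0$. Since $M^i/\hbar M^i$ embeds in $H^i(\gr\caA)$, the graded $U_\hbar$-module $M^i$ is finitely generated.

Choose $e\in\bbO\cap(e_\frl+\frn)$ with $e_\frl\in\bbO_\frl$. Let $x\in Y$ be the corresponding point over the origin of $G/P$. Completion at $\chi=(e,\cdot)$ is exact on finitely generated $U_\hbar$-modules \cite{L2}, and it kills $M^1$. The exact sequence
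\[
0\to M^0/\hbar M^0\to\Gamma(\gr\caA)\to M^1
\]
shows that $\widehat M^0/\hbar\widehat M^0$ is the product of the completions of $\gr\caA$ at the points over $e$. Let $\widehat\caA_x$ be the completion of $\caA_\hbar$ at $x$. Then $\widehat M^0\to\widehat\caA_x$ is surjective modulo $\hbar$, and hence surjective.

Since $\Gamma(\caA)=U/I$, the quotient of $M^0$ by $U_\hbar/I_\hbar$ is killed by a power of $\hbar$. We obtain a surjection of algebras
\[
\widehat\bbA[\hbar^{-1}]\otimes(\caW/I_\dagger)\simeq(\widehat U/\widehat I)[\hbar^{-1}]\longrightarrow\widehat\caA_x[\hbar^{-1}].
\]
As $d(I)=1$, the left side is a finite product of copies of the simple domain $\widehat\bbA[\hbar^{-1}]$. So the right side has no nonzero nilpotent elements. By Theorem \ref{losev} for $\frl$, the right side contains $U(\frl,e_\frl)/J_\dagger$. This is a product of matrix algebras of size $d(J)$. Therefore $d(J)=1$.
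\end{proof}

\subsection{Proof of Theorem \ref{thm4}}
By Theorem \ref{thm3}, the ideal $I_L$ is attached to a point of some irreducible component $C$ of $\caE(\frg,e)$. It suffices to show that $C$ is a $Q$-translate of $\varrho(\{y_0\}\times\frz^*)$, for some $\frl$ and some isolated point $y_0$. Indeed, translation by $Q$ does not change the attached ideal, and (\ref{rho}) then gives the theorem.

Let $W$ be the Weyl group. The infinitesimal character is a morphism $C\to\frh^*/W$. Choose an irreducible component $\widetilde C$ of $C\times_{\frh^*/W}\frh^*$ which maps onto $C$, and let $\lambda:\widetilde C\to\frh^*$ be the second projection. Let $\Phi_C$ be the set of roots $\alpha$ for which $\langle\lambda,\alpha^\vee\rangle$ is a constant integer. The roots in the span of $\Phi_C$ define a Levi subalgebra $\frl$. After conjugating by $W$ we may assume that $\frl$ is standard. The restriction of $\lambda$ to $\frh\cap[\frl,\frl]$ is constant.

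Consider a point of $\widetilde C$ at which the integral root system of $\lambda$ is exactly $\Phi_C$. Such points form the complement of countably many proper closed subsets, so they are dense. Let $y$ be its image in $C$.

By Duflo's theorem \cite[Kapitel 7]{J}, we have $I_y=\Ann L(\mu)$ for some $\mu$ in the orbit of $\lambda$ under the Weyl group of $\Phi_C$. Here $L(\mu)$ is the simple module of highest weight $\mu-\rho$. All integral roots of $\mu$ belong to $\frl$. Hence the highest weights of all composition factors of the Verma module differ from $\mu-\rho$ by sums of roots of $\frl$. It follows that $L(\mu)$ is induced from a simple highest weight module of $\frl$. Thus $I_y=\Ind J$ for a primitive ideal $J\subset U(\frl)$ with infinitesimal character $\mu$. In particular, $\bbO$ is induced from the orbit of $J$.

Lemma \ref{descent} gives $d(J)=1$. So $J$ is attached to a point $(y_0,\nu)$ of some $\caE(\frl,e_\frl)$. By (\ref{rho}), the ideal $I_{\varrho(y_0,\nu)}$ contains $I_y$. Both are primitive and have the same associated variety, so they are equal. By Theorem \ref{losev}(3), the point $y$ is a $Q$-translate of $\varrho(y_0,\nu)$.

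The infinitesimal character of $y_0$ does not depend on $y$. Hence there are only finitely many possibilities for $y_0$ and for the orbit of $e_\frl$. The sets $\varrho(\{y_0\}\times\frz^*)$ are closed and irreducible. Finitely many of their translates cover a dense subset of $C$, so one translate contains $C$. It equals $C$, because $C$ is a component.

Finally, $y_0$ is isolated. Otherwise it lies on an irreducible curve $Y_0$ in $\caE([\frl,\frl],e_\frl)$. Since $\varrho$ is finite, a translate of $\varrho(Y_0\times\frz^*)$ would then be an irreducible set containing $C$ and of larger dimension. \qed

\begin{remark}\label{rem}
For classical $\frg$, Topley \cite{T} proved that the primitive ideals with $d=1$ form the image of Losev's orbit method map \cite{L5}, which is injective on coadjoint orbits in these types. Theorem \ref{thm3} therefore attaches a unique coadjoint orbit to $\pi$.

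For exceptional $\frg$, each of the six orbits in Remark \ref{six} carries more than one ideal with $d=1$ \cite{P3}. Our argument does not exclude the ideals other than $I(\bbO)$. By Theorem \ref{thm4}, two things remain to be done in the exhaustion problem for annihilators. One must list the finitely many isolated ideals that are not unipotent, and decide whether the families induced from them contain annihilators of further unitary representations.
\end{remark}

\end{document}
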